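\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}

\title{The maximum of the height function of $\beta$-corners processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

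\begin{abstract}
We locate, up to an error of order one, the largest deviation of the height function of a $\beta$-corners process from its limit shape. For every $\beta>0$, the maximum over a compact domain in the liquid region equals $(2\log N-\frac34\log\log N)/(\pi\sqrt\beta)$ plus a tight random variable. In the discrete setting this covers uniformly random lozenge tilings of hexagons and trapezoids. In the continuous setting it covers the corners of invariant random matrices, and a one-level version gives tightness of the recentered maximum of the eigenvalue counting function of the Gaussian $\beta$-ensemble in the bulk. The proof starts from the particle shifts behind the multi-level loop equations of Dimitrov and Knizel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Preface}\label{S11}
Fix $\beta=2\theta>0$. A \emph{$\beta$-corners process} of size $N$ is a Markov chain $\ell^N,\ell^{N-1},\dots,\ell^1$, where level $k$ consists of $k$ particles $\ell^k_1>\dots>\ell^k_k$ on the real line. The top level $\ell^N$ may have any law. Given $\ell^k=\ell$, the next level $m=\ell^{k-1}$ has weight proportional to
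\begin{equation}\label{kernel}
\prod_{1\le r<r'\le k-1}(m_r-m_{r'})\cdot\prod_{r=1}^{k-1}f_r(m_r).
\end{equation}
In the \emph{continuous} process \eqref{kernel} is a density, $m_r$ ranges over $(\ell_{r+1},\ell_r)$, and $f_r(x)=\prod_{q}|x-\ell_q|^{\theta-1}$. In the \emph{discrete} process $\ell^k_r=\lambda^k_r-r\theta$ for integers $\lambda^k_1\ge\dots\ge\lambda^k_k$, the particle $m_r$ ranges over $\{\ell_{r+1}+\theta,\ell_{r+1}+\theta+1,\dots,\ell_r\}$, and
\begin{equation}\label{fr}
f_r(x)=\prod_{q>r}\frac{\Gamma(x-\ell_q)}{\Gamma(x-\ell_q+1-\theta)}\cdot\prod_{q\le r}\frac{\Gamma(\ell_q-x+\theta)}{\Gamma(\ell_q-x+1)}.
\end{equation}
These are the transition laws of the measures studied by Dimitrov and Knizel, see \cite[Sections 4.1 and 4.2]{DK}. For $\beta=1,2,4$ the continuous process lists the eigenvalues of all top-left corners of an orthogonally, unitarily or symplectically invariant matrix. For $\beta=2$ the discrete process with a fixed top level is a uniformly random Gelfand--Tsetlin pattern, that is, a uniformly random lozenge tiling of a trapezoid. For other $\beta$ it is the deformation of this tiling model by Jack polynomials.

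The \emph{height function} of the process is
\[
H(x,k)=\#\{r:\ell^k_r>x\}.
\]
Its fluctuations in the liquid region are described by the Gaussian free field in many cases; see \cite{Ken,Pet,BGG26} for tilings, \cite{Bor} for corners of Wigner matrices, and \cite{DK24} for a discrete family with general $\beta$. These theorems concern macroscopic averages, or finitely many distant points. The problem we address is to find the \emph{maximal} deviation of $H$ from its limit shape. This quantity depends on all scales, down to the distance between neighboring particles.

For the discrete Gaussian free field the maximum is well understood: its leading order was found in \cite{BDG}, tightness in \cite{BZ} and the limit law in \cite{BDZ}. General log-correlated Gaussian fields are treated in \cite{DRZ}. The same behavior is expected for non-Gaussian surfaces. For Ginzburg--Landau fields the leading order was obtained in \cite{BW}, and tightness around the mean in \cite{SWZ}. For lozenge tilings of polygons the deviation is known to be at most $N^{\varepsilon}$ \cite{Hua,AH}, and we know of no earlier result that identifies even the constant in front of $\log N$.

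In random matrix theory the analogous predictions go back to Fyodorov, Hiary and Keating \cite{FHK}; see \cite{FLD} for counting functions. For the circular $\beta$-ensemble, tightness was proved in \cite{CMN} and convergence in law in \cite{PZ}. On the real line, the leading order of the maximum of the counting function was found in \cite{CFLW} for $\beta=2$ and in \cite{BLZ} for all $\beta$. A leading order result for a two-dimensional field, generated by unitary Brownian motion, appears in \cite{BF}.

In this paper we obtain the leading term, the $\log\log N$ correction and tightness of the remainder. We do so for all $\beta>0$, in both settings, and both over two-dimensional regions and on a single level.

\subsection{Main results}\label{S12}
We first describe the limit shape. Put $\delta=\theta$ in the discrete setting and $\delta=0$ in the continuous one, and let
\[
g(p)=\frac{1-e^{-\delta p}}{\delta},\qquad\text{with } g(p)=p \text{ if }\delta=0.
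\]
The function $g$ maps $\mathbb S=\{p:0<-\Im p<\pi/\delta\}$ into the lower half-plane. We denote the upper half-plane by $\HH$, and take arguments in $(-\pi,\pi)$.

\begin{definition}\label{DefReg}
Let $\mu$ be a compactly supported probability measure on $\mathbb R$. In the continuous setting assume that $\mu$ is not a point mass. In the discrete setting assume that it has a density bounded by $1/\theta$, and is not uniform on an interval of length $\theta$. A sequence of top levels $\ell^N$ is \emph{$\mu$-regular} if for every compact $Z\subset\HH$ the random variables
\begin{equation}\label{reg}
\sup_{\zeta\in Z}\Big|\sum_{r=1}^N\arg(\zeta-\ell^N_r/N)-N\int\arg(\zeta-y)\,\mu(dy)\Big|
\end{equation}
are tight as $N\to\infty$.
\end{definition}

In other words, smooth linear statistics of the top level are within $O(1)$ of their limits. Nothing is assumed about smaller scales. For $\zeta\in\HH$ define
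\begin{equation}\label{labels}
\pp(\zeta)=\int\frac{\mu(dy)}{\zeta-y},\quad w(\zeta)=\frac{1}{g(\pp(\zeta))}-\delta,\quad s(\zeta)=\frac{\Im\zeta}{\Im w(\zeta)},\quad x(\zeta)=\zeta-s(\zeta)w(\zeta).
\end{equation}
By Lemma \ref{LemGeo} below, $\zeta\mapsto(x(\zeta),s(\zeta))$ is a diffeomorphism from $\HH$ onto an open set $\LL\subset\mathbb R\times(0,1)$, the \emph{liquid region}. The coordinate $s$ corresponds to level $(1-s)N$. The \emph{limit shape} is the function on $\LL$ given by
\begin{equation}\label{shape}
\pi\,\hh(x(\zeta),s(\zeta))=\int\arg(\zeta-y)\,\mu(dy)+s(\zeta)\Big(\arg g(\pp(\zeta))-\Im\big(\pp(\zeta)w(\zeta)\big)\Big).
\end{equation}
For $\KK\subset\LL$ we study the extreme deviations
\[
\mathsf M^{\pm}_N(\KK)=\sup\Big\{\pm\big(H(x,N-t)-N\hh(x/N,t/N)\big):\ x\in\mathbb R,\ t\in\mathbb Z,\ (x/N,t/N)\in\KK\Big\}.
\]

\subsubsection{Discrete setting}

\begin{theorem}\label{ThmD}
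Let $\beta>0$, and consider discrete $\beta$-corners processes with $\mu$-regular top levels.
\begin{enumerate}
\item[(a)] If $\KK\subset\LL$ is compact with non-empty interior, then for either sign the sequence
\[
\mathsf M^\pm_N(\KK)-\frac{1}{\pi\sqrt\beta}\Big(2\log N-\frac34\log\log N\Big)
\]
is tight as $N\to\infty$.
\item[(b)] Let $t_N$ be integers with $t_N/N\to s$, and let $J$ be a compact interval of positive length with $J\times\{s\}\subset\LL$. Then for either sign the sequence
\[
\mathsf M^\pm_N(J\times\{t_N/N\})-\frac{1}{\pi}\sqrt{\frac2\beta}\Big(\log N-\frac34\log\log N\Big)
\]
is tight as $N\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{RemHex}
Tilings of the hexagon with sides $a,b,c$ correspond to $\beta=2$, $N=a+b$ and $\lambda^N=(c^a,0^b)$, see \cite{CLP}. Suppose the sides are proportional to $N$ up to $O(1)$. Then \eqref{reg} is the error of a Riemann sum and is bounded, with $\mu$ equal to Lebesgue measure on two intervals. The liquid region is the interior of the inscribed ellipse. Thus, in any compact domain inside this ellipse, the largest deviation of the height of a uniformly random tiling is
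\[
\frac{\sqrt2}{\pi}\log N-\frac{3}{4\sqrt2\,\pi}\log\log N+O_{\mathbb P}(1).
\]
For deterministic top levels one may also center $H$ by its expectation, see Remark \ref{RemMean}.
\end{remark}

\subsubsection{Continuous setting}

\begin{theorem}\label{ThmC}
For every $\beta>0$, both conclusions of Theorem \ref{ThmD} hold for continuous $\beta$-corners processes with $\mu$-regular top levels.
\end{theorem}

\begin{corollary}\label{CorG}
Let $\beta>0$, and let $(y_1,\dots,y_n)$ have density proportional to $\prod_{r<r'}|y_r-y_{r'}|^\beta\prod_re^{-\beta ny_r^2/4}$. For every compact interval $J\subset(-2,2)$ of positive length and either sign, the sequence
\[
\sup_{x\in J}\pm\Big(\#\{r:y_r>x\}-\frac{n}{2\pi}\int_x^2\sqrt{4-y^2}\,dy\Big)-\frac1\pi\sqrt{\frac2\beta}\Big(\log n-\frac34\log\log n\Big)
\]
is tight.
\end{corollary}

\begin{remark}
All of these statements concern the bulk. We do not treat the neighborhood of the frozen boundary, and we do not prove convergence in law.
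\end{remark}

We now describe the proof and the origin of its ingredients. The multi-level Nekrasov equations of \cite{DK}, which extend those of \cite{BGG,Nek}, come from pairing each configuration with one in which particles are shifted by a single step. The ratio of the two weights is a rational function of the adjacent levels, and a shift that would break the interlacing is accompanied by a zero. We apply this pairing to two consecutive levels, with polynomial observables in place of the rational ones of \cite{DK}. The equations then close, and give all moments of one step of the chain exactly. The resulting estimates hold down to a bounded distance from the real line. Reading a loop equation as a statement about one step of a chain is the point of view of Gorin and Huang \cite{GH}, and following complex characteristics is a standard way to obtain rigidity, see \cite{HL,Hua}.

Two further arguments lead to $O(1)$ precision. First, we add to the height a penalty that measures the local distance to the limit shape. Its drift absorbs the nonlinear terms, so no uniform local law is needed. Second, we compare a smoothed maximum of the resulting martingales with that of a Gaussian field. This is Lindeberg's method, as applied to maxima by Chatterjee \cite{Cha}. The sum of the worst-case replacement errors would be far too large. We instead charge each error to the coordinate that produced it, as a drift, and the total drift of each coordinate is bounded or paid for by the penalty.

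\subsection*{Outline}
Section \ref{S2} derives the polynomial loop equations and the one-step estimates. Section \ref{S3} applies them along characteristics. In Section \ref{S4} we carry out the Gaussian comparison, see Proposition \ref{PropMain}, and prove the main results.

\section{General setup and the equations}\label{S2}
From here on the two settings are treated together. The main statement of this section is Proposition \ref{PropLoop}.

\subsection{Preliminary computations}\label{S21}
We write $B(z,r)$ for a closed disc and $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

\begin{lemma}\label{LemGeo}
We have $s(\zeta)\in(0,1)$ for $\zeta\in\HH$. For every compact $Z\subset\HH$ there is $c>0$ such that
\begin{equation}\label{pick}
\sqrt{s(\zeta)s(\zeta')}\,|w(\zeta)-w(\zeta')|\le(1-c)|\zeta-\zeta'|\qquad\text{for }\zeta,\zeta'\in Z.
\end{equation}
The map $\zeta\mapsto(x(\zeta),s(\zeta))$ is a diffeomorphism onto an open set.
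\end{lemma}

\begin{proof}
Since $\pp(\HH)\subset\mathbb S$, the function $w$ maps $\HH$ to itself, and $w(\zeta)=\zeta+O(1)$ at infinity. It is a translation only for the measures excluded in Definition \ref{DefReg}. The Nevanlinna representation therefore gives $\Im w(\zeta)>\Im\zeta$. Moreover $w$ is not an automorphism of $\HH$, so the Schwarz--Pick inequality is strict, also in its infinitesimal form. By compactness this yields \eqref{pick}. It follows that $\zeta-sw(\zeta)=x$ has at most one solution in $\HH$ for real $(x,s)$, and that $1-sw'(\zeta)\ne0$ there. The implicit function theorem finishes the proof.
\end{proof}

For non-real $z$ we set
\begin{equation}\label{defs}
A_k(z)=\prod_{r=1}^k(z-\ell^k_r),\quad p_k=\frac{A_k'}{A_k},\quad \tilde p_k(z)=\int_0^1p_k(z-\delta v)\,dv,\quad G_k=g(\tilde p_k).
\end{equation}
Thus $\theta A_kG_k$ equals $A_k(z)-A_k(z-\theta)$ in the discrete setting and $\theta A_k'(z)$ in the continuous one. For $z\in\HH$ let $h_k(z)=\sum_r\arg(z-\ell_r^k)$, which is the harmonic extension of $\pi H(\cdot,k)$. Interlacing gives
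\begin{equation}\label{interlace}
-\pi<h_{k-1}(z)-h_k(z)<0,\qquad H(x,k)-H(x,k-1)\in\{0,1\}.
\end{equation}

\begin{lemma}\label{LemDet}
Let $z\in\HH$, $\eta=\Im z$, and let $x\in\mathbb R$ satisfy $|z-x|\le C_0\eta$. Then $|\pi H(x,k)-h_k(z)|\le C\eta|p_k(z)|$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
For real $y$ we claim that
\[
\Big|\pi\mathbf 1\{y>x\}-\arg(z-y)-\Im\frac{x-z}{z-y}\Big|\le\frac{C\eta^2}{|z-y|^2}.
\]
If $|z-y|\ge2|z-x|$, the left side is $|\Im(\log(1+v)-v)|$ with $v=(x-z)/(z-y)$. Otherwise the left side is bounded and $\eta/|z-y|$ is bounded below. We sum the claim over the particles and use $\sum_r\eta|z-\ell_r^k|^{-2}=|\Im p_k(z)|$.
\end{proof}

\subsection{Polynomial loop equations}\label{S22}
For the rest of Section \ref{S2} we condition on level $k\ge2$, and drop the index $k$ from $A,p,\tilde p,G$. Let $\nabla\varphi(z)=\varphi(z+1)-\varphi(z)$ in the discrete setting and $\nabla\varphi=\varphi'$ in the continuous one. Let $\Delta=\prod_{a<b}(z_b-z_a)$, and let $\nabla_T$ denote the application of $\nabla$ in each variable $z_a$ with $a\in T$.

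\begin{proposition}\label{PropLoop}
The function $G$ maps $\HH$ into the lower half-plane. Put
\[
R=\frac1G,\qquad V=\frac{kA_{k-1}}{AG}.
\]
Then for all $n\ge1$ and distinct non-real $z_1,\dots,z_n$,
\begin{equation}\label{loop}
\E\prod_{a=1}^nV(z_a)=\prod_{j=0}^{n-1}\frac{k\theta}{k\theta+j}\cdot\sum_{T\subseteq\{1,\dots,n\}}\frac{\nabla_T\Delta}{\Delta}\prod_{a\in T}\frac{R(z_a)}{\theta}.
\end{equation}
\end{proposition}

\begin{remark}
In the continuous setting, the case $n=1$ is the known fact that the expected characteristic polynomial of a corner is the normalized derivative, see \cite{GM}.
\end{remark}

\begin{proof}
\textbf{Step 1.} For a polynomial $\varphi$ put $\mathcal D\varphi=A\nabla\varphi+\theta AG\varphi$. We claim that $\mathcal D\varphi$ has zero sum, or zero integral, against each $f_r$.

In the discrete setting $\mathcal D\varphi(x)=A(x)\varphi(x+1)-A(x-\theta)\varphi(x)$. If $x$ and $x+1$ are both allowed positions of $m_r$, then \eqref{fr} gives the shift relation
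\[
f_r(x)A(x)=f_r(x+1)A(x+1-\theta),
\]
compare \cite[Section 2.1]{DK}. So the first term at $x$ cancels the second term at $x+1$. The two unpaired terms, at $x=\ell_r$ and $x=\ell_{r+1}+\theta$, vanish because $A(\ell_r)=A(\ell_{r+1})=0$. In the continuous setting $f_r\mathcal D\varphi=\pm(|A|^\theta\varphi)'$, and the boundary terms vanish for the same reason.

\smallskip\noindent\textbf{Step 2.} The polynomial $P_j=\mathcal D(z^j)/(k\theta+j)$ is monic of degree $k-1+j$. The Vandermonde determinant of $m_1,\dots,m_{k-1},z_1,\dots,z_n$ equals $\Delta(m)\Delta(z)\prod_aA_{k-1}(z_a)$. It does not change if we replace its last $n$ monomials by $P_0,\dots,P_{n-1}$. We then sum or integrate row $r$ against $f_r$ for each $r\le k-1$. By Step 1 the resulting matrix is block triangular. Dividing by the same expression for $n=0$, we get from \eqref{kernel}
\[
\E\prod_{a=1}^nA_{k-1}(z_a)=\frac{\det[P_{j-1}(z_a)]_{a,j=1}^n}{\Delta(z)}.
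\]
For $n=1$ this says $G=k\,\E[A_{k-1}/A]$, so $\Im G<0$ on $\HH$ by \eqref{interlace}. For general $n$ we write $\mathcal D\varphi=\theta AG(\varphi+\theta^{-1}R\nabla\varphi)$ and expand the determinant by linearity in its rows. This gives \eqref{loop}.
\end{proof}

Let $U=V-1$ and $R[z,z']=(R(z)-R(z'))/(z-z')$, with $R[z,z]=R'(z)$. The cases $n=1,2$ of \eqref{loop} read
\begin{equation}\label{second}
\E U(z)=0,\qquad \E\, U(z)U(z')=\frac{kR[z,z']-1}{k\theta+1}.
\end{equation}

\subsection{One-step estimates}\label{S23}
On $\HH$ put $\xi=\arg V$ and $\nu=V'/V$. By \eqref{interlace} and Proposition \ref{PropLoop}, $\xi$ is harmonic, $|\xi|<\pi$, and
\begin{equation}\label{step}
h_{k-1}=h_k+\arg G+\xi,\qquad p_{k-1}=p+(R-\delta)\tilde p\,'+\nu.
\end{equation}
The second identity uses $g'/g=1/g-\delta$.

\begin{lemma}\label{LemStep}
Fix a compact set $S\subset\mathbb S$ and $C_0>0$. There are $C,\eta_0$ such that the following holds whenever $\eta=\Im z_0\in[\eta_0,C_0k]$ and $p(z_0)\in S$. At every point of $B(z_0,\eta/2)$,
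\begin{gather}
|p|+|\tilde p|+|R|\le C,\qquad |p'|\le C\eta^{-1},\qquad |p''|\le C\eta^{-2},\label{apriori}\\
\|U\|_4+\|\xi\|_4\le C\eta^{-1/2},\qquad\|\xi-\Im U\|_2\le C\eta^{-1},\qquad|\E\xi|\le C\big(|R'|+k^{-1}+\eta^{-3/2}\big),\label{xi}\\
|\nu|\le C\eta^{-1},\qquad\|\nu\|_4\le C\eta^{-3/2},\qquad|\E\nu|\le C\eta^{-2}.\label{nu}
\end{gather}
\end{lemma}

\begin{proof}
The function $p$ maps $\HH$ into the lower half-plane, so the Schwarz--Pick lemma bounds it on $B(z_0,0.9\eta)$. Cauchy's estimates bound its derivatives on $B(z_0,0.8\eta)$. Hence $G(z_0)=g(p(z_0)+O(\eta^{-1}))$ lies in a fixed compact subset of the lower half-plane. The Schwarz--Pick lemma, now applied to $G$, gives $|R|\le C$ on $B(z_0,0.9\eta)$. This proves \eqref{apriori}.

Let $n\le4$, and let $z_a$ lie on the circle of radius $(0.7+0.02a)\eta$ around $z_0$ or $\bar z_0$. All mutual distances are then comparable to $\eta$, so
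\[
\frac{\nabla_T\Delta}{\Delta}=O(\eta^{-|T|}),\qquad\frac{\nabla_{\{a\}}\Delta}{\Delta}=\sum_{b\ne a}\frac1{z_a-z_b}+O(\eta^{-2}).
\]
Substituting into \eqref{loop} gives
\[
\E\prod_{a=1}^nV(z_a)=1+\frac1\theta\sum_{a<b}\Big(R[z_a,z_b]-\frac1k\Big)+O(\eta^{-2}).
\]
By the maximum principle in each variable, this remains true for all $z_a\in B(z_0,0.7\eta)\cup B(\bar z_0,0.7\eta)$. When we expand $\E\prod_{a=1}^4(V(z_a)-1)$, the constants and the pair terms cancel. The choice $(z,z,\bar z,\bar z)$ gives $\E|U(z)|^4\le C\eta^{-2}$ on $B(z_0,0.7\eta)$.

Since $\xi$ is bounded, for all values of $U$ we have
\[
|\xi|\le C|U|,\qquad|\xi-\Im U|\le C|U|^2,\qquad|\xi-\Im U+\tfrac12\Im U^2|\le C|U|^3.
\]
Together with \eqref{second} these give \eqref{xi}, and also $|\E\xi|\le C\eta^{-1}$, on $B(z_0,0.7\eta)$. Finally $\nu=2\ii\,\partial_z\xi$. The gradient of a harmonic function at the center of a circle of radius $\eta/5$ is at most $C/\eta$ times the mean of its modulus on that circle. Applying this to $\xi$ and to $\E\xi$ proves \eqref{nu}.
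\end{proof}

\section{Application of the equations along characteristics}\label{S3}
This section attaches a process to each point of the liquid region and estimates its increments.

\subsection{Notation}\label{S31}
Fix a compact set $\KK'\subset\LL$. Constants in this section depend only on $\beta,\mu,\KK'$, and $N$ is large. Let $I$ be any non-empty set of points $i=(x_i,t_i)\in\mathbb Z^2$ with $i/N\in\KK'$. The field of interest is
\[
Y_i=\pi\big(H(x_i,N-t_i)-N\hh(i/N)\big).
\]
We regard $t=N-k$ as time, and write $\E_t$ for the conditional expectation given $\ell^N,\dots,\ell^{N-t}$. Norms of increments from $t$ to $t+1$ are conditional as well. Note that $cN\le t_i\le(1-c)N$.

Let $\zeta_i\in\HH$ correspond to $i/N$ under \eqref{labels}, and put $w_i=w(\zeta_i)$ and $b_i=\Im w_i$. For $0\le t<t_i$ define
\[
\tau_i=\tau_i(t)=t_i-t,\qquad \chi_t(\zeta)=N\zeta-tw(\zeta),\qquad z_i(t)=\chi_t(\zeta_i)=x_i+\tau_iw_i.
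\]
So $z_i(t)$ moves along a straight line and reaches $x_i$ at time $t_i$. By \eqref{pick},
\begin{equation}\label{bilip}
|z_i(t)-z_j(t)|\ge cN|\zeta_i-\zeta_j|\ \text{ for }t<\min(t_i,t_j),\qquad|\chi_t'(\zeta_i)|\ge cN.
\end{equation}
We fix $\kappa>0$ so small that the discs $B(\zeta_i,3\kappa)$ lie in a fixed compact set $Z\subset\HH$, that $\chi_t/N$ is uniformly bi-Lipschitz on each of them, and that
\begin{equation}\label{inclusion}
\chi_t\big(B(\zeta_i,3\rho)\big)\subset B\big(z_i(t),\tau_ib_i/4\big),\qquad\text{where }\rho=\kappa\tau_i/N.
\end{equation}
We measure the distance to the limit by
\begin{gather*}
u_i(t)=h_{N-t}(z_i(t))-N\int\arg(\zeta_i-y)\,\mu(dy)-t\Big(\arg g(\pp(\zeta_i))-\Im\big(\pp(\zeta_i)w_i\big)\Big),\\
q_t(\zeta)=p_{N-t}(\chi_t(\zeta))-\pp(\zeta),\qquad\EE_i(t)=\frac1{2\pi}\int_0^{2\pi}|q_t(\zeta_i+\rho e^{\ii\phi})|^2\,d\phi.
\end{gather*}
Since $q_t$ is holomorphic, $|q_t(\zeta_i)|^2\le\EE_i(t)$. Lemma \ref{LemDet}, \eqref{interlace} and \eqref{shape} therefore give a constant $C_3$ such that
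\begin{equation}\label{terminal}
\EE_i(t)\le1\quad\text{implies}\quad|Y_i-u_i(t)|\le C_3\tau_i(t).
\end{equation}
Finally, for $\tau_i,\tau_j\ge2$ put
\begin{equation}\label{Sigma}
\omega_i=\tau_i^{-3/2}+\frac1N,\qquad\Sigma_{ij}(t)=\frac1\beta\Re\frac{2\ii\sqrt{b_ib_j}}{z_i(t+1)-\overline{z_j(t+1)}}.
\end{equation}
The sum of $\omega_i$ over $t$ is bounded. The matrix $\Sigma(t)$ is positive semidefinite, because $\ii/(z-\bar z')=\int_0^\infty e^{\ii vz}\overline{e^{\ii vz'}}dv$. Since $|w_i-\bar w_j-2\ii\sqrt{b_ib_j}|\le C|\zeta_i-\zeta_j|$, we get from \eqref{bilip} that
\begin{equation}\label{Sigma2}
\Sigma_{ij}(t)=\frac1\beta\Re\frac{w_i-\bar w_j}{z_i(t+1)-\overline{z_j(t+1)}}+O(N^{-1}),\qquad|\Sigma_{ij}(t)|\le\frac{C}{\tau_i+\tau_j}.
\end{equation}

\subsection{Drift and covariance}\label{S32}
The next lemma introduces the penalty $\Lambda_i$. Its drift has a definite sign, up to summable terms, and has the same size as the nonlinear part of the drift of $u_i$.

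\begin{lemma}\label{LemDrift}
There are constants $c_1\in(0,1/2)$ and $\tau_*,C_1,C_2,C$ with the following properties. Let
\[
\Lambda_i(t)=\tau_ie^{C_1\tau_i/N}\EE_i(t),\qquad\hat u_i=u_i(t+1)-\E_tu_i(t+1),\qquad\hat\Lambda_i=\Lambda_i(t+1)-\E_t\Lambda_i(t+1).
\]
If $\tau_i\ge\tau_*$ and $\EE_i=\EE_i(t)\le c_1$, then
\begin{gather}
\sqrt{\EE_i(t+1)}\le\sqrt{\EE_i}+C\tau_i^{-1},\label{Da}\\
\E_t\Lambda_i(t+1)-\Lambda_i(t)\le-\EE_i/2+C\omega_i,\label{Db}\\
|\E_tu_i(t+1)-u_i(t)|\le C_2\EE_i+C\omega_i,\label{Dc}\\
|\hat u_i|+|\hat\Lambda_i|\le C,\qquad\|\hat u_i\|_4\le C\tau_i^{-1/2},\qquad\|\hat\Lambda_i\|_4\le C\tau_i^{-1/2}\big(\sqrt{\EE_i}+\tau_i^{-1}\big).\label{Dd}
\end{gather}
If $j$ satisfies the same two assumptions, then
\begin{equation}\label{De}
|\E_t\hat u_i\hat u_j-\Sigma_{ij}(t)|\le C\big(\sqrt{\EE_i}/\tau_i+\sqrt{\EE_j}/\tau_j+\omega_i+\omega_j\big).
\end{equation}
\end{lemma}

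\begin{proof}
There are four steps. We write $\tau=\tau_i$, $\EE=\EE_i$, $k=N-t$, and use the notation of Section \ref{S2} for level $k$. For small $c_1$ the value $p(z_i(t))=\pp(\zeta_i)+q_t(\zeta_i)$ lies in a fixed compact subset of $\mathbb S$. So Lemma \ref{LemStep} applies with $z_0=z_i(t)$ and $\eta=\tau b_i$, and its constants remain valid if $c_1$ is decreased.

\smallskip\noindent\textbf{Step 1.} We bound $p'$ in two ways. On $B(\zeta_i,\rho/2)$ we have $|q_t|\le C\sqrt\EE$, and the image of this disc under $\chi_t$ contains $B(z_i(t),4c'\tau)$ for some $c'>0$. On the latter disc, $|p-\pp(\zeta_i)|\le C(\sqrt\EE+\tau/N)$. Cauchy's estimate and $R=1/g(\tilde p)$ then give, for large $\tau_*$,
\begin{equation}\label{inner}
|p'|+|\tilde p\,'|+|R'|\le C\Big(\frac{\sqrt\EE}{\tau}+\frac1N\Big)\text{ on }B(z_i(t),2c'\tau),\qquad R(z_i(t+1))=w_i+\delta+O\Big(\sqrt\EE+\frac1N\Big).
\end{equation}

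By \eqref{inclusion} and \eqref{apriori}, $q_t$ is bounded on $B(\zeta_i,3\rho)$. The mean of $|q_t|^2$ over a circle around $\zeta_i$ is a log-convex function of the logarithm of the radius. As $1-\log2/\log3>1/3$, the mean at radius $2\rho$ is at most $C\EE^{1/3}$. Hence $|q_t'|\le C\EE^{1/6}/\rho$ on $B(\zeta_i,\rho)$, and
\begin{equation}\label{outer}
|p'(\chi_t(\zeta))|\le C\big(\EE^{1/6}/\tau+1/N\big)\qquad\text{for }\zeta\in B(\zeta_i,\rho).
\end{equation}

\smallskip\noindent\textbf{Step 2.} We treat $\EE_i$ and $\Lambda_i$. Let $\zeta\in B(\zeta_i,\rho)$, $z=\chi_t(\zeta)$ and $z^+=z-w(\zeta)$. By \eqref{step} and \eqref{apriori},
\[
q_{t+1}(\zeta)-q_t(\zeta)=\big(R(z^+)-\delta-w(\zeta)\big)p'(z)+O(\tau^{-2})+\nu(z^+),
\]
where only the last term is random given level $k$. The first factor is
\[
\frac1{g(\tilde p(z^+))}-\frac1{g(\pp(\zeta))}=O\big(|q_t(\zeta)|+\tau^{-1}\big).
\]
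In particular $|q_{t+1}-q_t|\le C/\tau$. Circle means of $|q_{t+1}|^2$ increase with the radius, so \eqref{Da} follows.

Write $q_{t+1}=a+\hat\nu$, where $a=\E_tq_{t+1}$ is holomorphic. By \eqref{nu} and \eqref{outer}, on $B(\zeta_i,\rho)$ we have
\[
|a|\le|q_t|\Big(1+\frac{C\EE^{1/6}}{\tau}+\frac CN\Big)+C\tau^{-2},\qquad|\hat\nu|\le C\tau^{-1},\qquad\|\hat\nu\|_4\le C\tau^{-3/2}.
\]
We use monotonicity in the radius again, together with $C\sqrt\EE\tau^{-2}\le\EE/(4\tau)+C'\tau^{-3}$. For small $c_1$ this gives
\[
\E_t\EE_i(t+1)\le\EE\Big(1+\frac1{2\tau}+\frac{C_1}N\Big)+C\tau^{-3},
\]
which defines $C_1$. Since $(\tau-1)(1+\frac1{2\tau})\le\tau-\frac12$, we obtain \eqref{Db}. Moreover, $\hat\Lambda_i$ is a deterministic factor of size $O(\tau)$ times a circle mean of $2\Re(\bar a\hat\nu)+|\hat\nu|^2-\E_t|\hat\nu|^2$. This proves the claims about $\hat\Lambda_i$ in \eqref{Dd}.

\smallskip\noindent\textbf{Step 3.} We treat $u_i$. Now let $z=z_i(t)$, $z^+=z-w_i$, $q=q_t(\zeta_i)$ and $\alpha=\sqrt\EE/\tau+1/N$. The derivative of $\log g$ at $\pp(\zeta_i)$ is $w_i$. Taylor expansion and \eqref{inner} give
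\begin{align*}
h_k(z^+)-h_k(z)&=-\Im\big(w_i\pp(\zeta_i)\big)-\Im(w_iq)+O(\alpha),\\
\arg G(z^+)&=\arg g(\pp(\zeta_i))+\Im(w_iq)+O(\EE+\alpha).
\end{align*}
The terms linear in $q$ cancel in the sum. By \eqref{step},
\[
u_i(t+1)-u_i(t)=\xi(z^+)+O(\EE+\alpha),
\]
where the error is determined by level $k$. Thus $\hat u_i=\xi(z^+)-\E_t\xi(z^+)$. Now \eqref{Dc} and the rest of \eqref{Dd} follow from \eqref{xi}, \eqref{inner} and $\alpha\le\EE+\omega_i$.

\smallskip\noindent\textbf{Step 4.} We prove \eqref{De}. Write $z_i,z_j$ for the positions at time $t+1$, and let $\mathcal R$ be the sum in parentheses in \eqref{De}. By \eqref{xi}, replacing $\hat u_i$ and $\hat u_j$ by $\Im U(z_i)$ and $\Im U(z_j)$ changes their covariance by $O(\tau_i^{-3/2}+\tau_j^{-3/2})$. By \eqref{second},
\[
\E_t\Im U(z_i)\Im U(z_j)=\frac{k}{2(k\theta+1)}\Re\big(R[z_i,\bar z_j]-R[z_i,z_j]\big),
\]
and the prefactor is $\beta^{-1}+O(1/N)$. As $|z_i-\bar z_j|\ge c(\tau_i+\tau_j)$, equations \eqref{inner} and \eqref{Sigma2} show that the first term contributes $\Sigma_{ij}(t)+O(\mathcal R)$.

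It remains to show that $R[z_i,z_j]=O(\mathcal R)$. Assume $\tau_i\ge\tau_j$. If $|z_i-z_j|\le c'\tau_i$, we use the bound on $R'$ in \eqref{inner}. Otherwise \eqref{inner} gives $R[z_i,z_j]=(w_i-w_j)/(z_i-z_j)+O(\mathcal R)$, and this quotient is $O(1/N)$ by \eqref{bilip}.
\end{proof}

\section{Comparison with a Gaussian field}\label{S4}
Here we compare $Y$ with a log-correlated Gaussian field and deduce the main results. For $\gamma>0$ and $y\in\mathbb R^I$ define
\[
S_\gamma(y)=\frac1\gamma\log\sum_{i\in I}e^{\gamma y_i},\qquad F(y)=\frac{e^{\gamma S_\gamma(y)}}{1+e^{\gamma S_\gamma(y)}}.
\]
A scalar added to a vector is added to each coordinate. The function $F$ increases in every coordinate, and $F(y-r)$ is the logistic function of $\gamma(S_\gamma(y)-r)$.

\subsection{A replacement lemma}\label{S41}

\begin{lemma}\label{LemRep}
For all $\gamma>0$ and $B\ge1$ there is $C_*\ge1$, independent of $I$, with the following property. Let $m,m'$ be centered random vectors in $\mathbb R^I$ with $\E e^{12\gamma|m_i|}\le B$ and $\E e^{12\gamma|m'_i|}\le B$ for all $i$. Suppose that $e\in[0,1/C_*]^I$ satisfies
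\begin{equation}\label{match}
|\E m_im_j-\E m'_im'_j|\le e_i+e_j,\qquad\|m_i\|_4^3+\|m'_i\|_4^3\le e_i
\end{equation}
for all $i,j$. Then for every $y\in\mathbb R^I$,
\[
\E F(y+m-C_*e)\le\E F(y+m')\le\E F(y+m+C_*e).
\]
\end{lemma}

\begin{proof}
Put $\pi_0=(1+\sum_je^{\gamma y_j})^{-1}$ and $\pi_i=\pi_0e^{\gamma y_i}$, so that $\pi_0+\sum_i\pi_i=1$ and $\partial_iF=\gamma\pi_0\pi_i$. Differentiating further gives
\begin{equation}\label{derivs}
\sum_j|\partial_i\partial_jF|+\sum_{j,l}|\partial_i\partial_j\partial_lF|\le C\partial_iF.
\end{equation}
For $v\in\mathbb R^I$, Jensen's inequality gives
\begin{equation}\label{ratio}
\frac{\partial_iF(y+v)}{\partial_iF(y)}=e^{\gamma v_i}\Big(\pi_0+\sum_j\pi_je^{\gamma v_j}\Big)^{-2}\le\exp\Big(\gamma|v_i|+2\gamma\sum_j\pi_j|v_j|\Big).
\end{equation}
For $v=\sigma m$ with $\sigma\in[0,1]$, the fourth moment of the right side is at most $B$, by convexity.

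We expand $F(y+m)$ to second order. By \eqref{derivs} and $3|m_im_jm_l|\le|m_i|^3+|m_j|^3+|m_l|^3$, the remainder is at most $C\int_0^1\sum_i\partial_iF(y+\sigma m)|m_i|^3d\sigma$. By \eqref{ratio} and H\"older's inequality, its expectation is at most $C\sum_i\partial_iF(y)e_i$. The same holds for $m'$. The first order terms have mean zero, and the second order terms are compared using \eqref{match} and \eqref{derivs}. We conclude that for all $y$
\begin{equation}\label{lind}
|\E F(y+m)-\E F(y+m')|\le C'\sum_i\partial_iF(y)e_i,
\end{equation}
with $C'$ depending only on $\gamma$ and $B$.

The equality in \eqref{ratio} shows that a shift by a vector in $[0,1]^I$ multiplies $\partial_iF$ by at least $e^{-2\gamma}$. Together with Jensen's inequality, it also gives $\E\partial_iF(y+m')\ge B^{-2}\partial_iF(y)$. Therefore
\[
\E F(y+m'+C_*e)-\E F(y+m')\ge C_*e^{-2\gamma}B^{-2}\sum_i\partial_iF(y)e_i.
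\]
For $C_*\ge C'e^{2\gamma}B^2$, this and \eqref{lind} give $\E F(y+m)\le\E F(y+m'+C_*e)$. Replacing $y$ by $y-C_*e$ proves the first inequality, and exchanging $m$ with $m'$ proves the second.
\end{proof}

\subsection{The comparison}\label{S42}
We return to the setting of Section \ref{S31}.

\begin{proposition}\label{PropMain}
Fix $\gamma,A_0>0$. There is $C$, independent of $N$ and $I$, such that for all large $N$ there is a centered Gaussian vector $(X_i)_{i\in I}$ with
\begin{equation}\label{logcor}
\Big|\beta\,\E X_iX_j-\log\frac{N}{1+|i-j|}\Big|\le C
\end{equation}
and the following property. On the event that \eqref{reg} is at most $A_0$, for either sign and all $r\in\mathbb R$,
\begin{equation}\label{sandwich}
\E F(X-r-C)\le\E_0F(\pm Y-r)\le\E F(X-r+C).
\end{equation}
\end{proposition}

\begin{proof}
The estimates of Section \ref{S3} are unchanged when $(Y,u)$ is replaced by $(-Y,-u)$, so we consider only $+Y$. We condition on a top level in the given event. Then $|u_i(0)|\le A_0$. The expression inside the modulus in \eqref{reg} is the imaginary part of a primitive of $Nq_0$. Hence $\EE_i(0)=O(N^{-2})$, and $\Lambda_i(0)\le1$ for large $N$.

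\smallskip\noindent\textbf{Step 1.} We fix the constants and define the martingales. Put
\[
K=\max\big(2(C_2+1),\,4(C_3+1)/c_1\big).
\]
By \eqref{Dd}, the variables $\hat u_i\pm K\hat\Lambda_i$ are bounded whenever Lemma \ref{LemDrift} applies, and by \eqref{Sigma2} so are the variances $\Sigma_{ii}(t)$. These bounds determine a constant $B$ for Lemma \ref{LemRep}, and hence $C_*$. We set $\varepsilon=1/C_*$. A large integer $\tau_0\ge\tau_*$ will be chosen last. Let
\[
T_i=\min\{t\ge0:\ \tau_i(t)\le\tau_0\ \text{ or }\ \EE_i(t)>c_1/4\}.
\]
By \eqref{Da}, $\EE_i(T_i)\le c_1$ if $\tau_0$ is large. Define the martingale increments
\[
m_i^\pm(t)=\mathbf 1\{t<T_i\}\big(\hat u_i\pm K\hat\Lambda_i\big),\qquad 0\le t<N.
\]
Let $m'(t)$ be centered Gaussian vectors, independent of each other and of the process, with covariances $\Sigma_{ij}(t)\mathbf 1\{\tau_i,\tau_j>\tau_0\}$. We put $X=\sum_tm'(t)$.

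\smallskip\noindent\textbf{Step 2.} We check that, conditionally on the past, each pair $m^\pm(t),m'(t)$ satisfies \eqref{match} with
\[
e_i(t)=\begin{cases}\varepsilon\EE_i(t)+C_4\omega_i&\text{if }t<T_i,\\ \varepsilon&\text{if }T_i\le t<t_i-\tau_0,\\0&\text{if }t\ge t_i-\tau_0,\end{cases}
\]
where $C_4$ does not depend on $\tau_0$. If $t<\min(T_i,T_j)$, then by \eqref{Dd} and \eqref{De} the covariances differ by at most
\[
C\big(\sqrt{\EE_i}+\sqrt{\EE_j}\big)\big(\tau_i^{-1}+\tau_j^{-1}\big)+C(\omega_i+\omega_j).
\]
This is at most $e_i+e_j$ for large $C_4$. If $t\ge t_i-\tau_0$, both covariances vanish. If $T_i\le t<t_i-\tau_0$, they differ by at most $C/\tau_0\le\varepsilon$, by \eqref{Sigma2}. The cases with $i$ and $j$ exchanged are the same. The sum of the cubed norms in \eqref{match} is at most $C\tau_i^{-3/2}\mathbf 1\{\tau_i>\tau_0\}$, which is at most $e_i$ for large $C_4$ and $\tau_0$. Finally, $e_i\le\varepsilon$ when $\tau_0$ and $N$ are large. We now fix $\tau_0$.

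We replace the increments one at a time. At time $t$ we condition on the process up to time $t$ and on all later Gaussian vectors, and apply Lemma \ref{LemRep}. With $W^\pm=\sum_t(m^\pm(t)\mp C_*e(t))$ this gives
\begin{equation}\label{W}
\E_0F(W^+-r)\le\E F(X-r)\le\E_0F(W^--r)\qquad\text{for all }r.
\end{equation}

\smallskip\noindent\textbf{Step 3.} We show that almost surely
\begin{equation}\label{path}
W_i^--C\le Y_i\le W_i^++C\qquad\text{for all }i\in I.
\end{equation}
Together with \eqref{W} this proves \eqref{sandwich}. By \eqref{Db}, \eqref{Dc} and the choice of $K$, the drift of $u_i+K\Lambda_i$ at a time $t<T_i$ is at most $-\EE_i+C\omega_i\le-C_*e_i(t)+C'\omega_i$. Summing over $t$ gives
\[
u_i(T_i)+K\Lambda_i(T_i)\le\sum_{t<T_i}\big(m_i^+(t)-C_*e_i(t)\big)+C\le W_i^++\tau_i(T_i)+C.
\]
By \eqref{terminal} we obtain
\[
Y_i\le W_i^++C+\big[(C_3+1)\tau_i(T_i)-K\Lambda_i(T_i)\big].
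\]
If $\tau_i(T_i)=\tau_0$, the bracket is at most $(C_3+1)\tau_0$. Otherwise $\Lambda_i(T_i)\ge c_1\tau_i(T_i)/4$, and the bracket is non-positive by the choice of $K$. This is the upper bound in \eqref{path}. The same argument applied to $-u_i+K\Lambda_i$, whose martingale increments are $-m_i^-$, gives the lower bound.

\smallskip\noindent\textbf{Step 4.} We prove \eqref{logcor}. Assume $t_i\le t_j$ and let $d(t)=z_i(t)-\overline{z_j(t)}$. Then $d(t)-d(t+1)=w_i-\bar w_j$, so \eqref{Sigma2} gives
\[
\beta\Sigma_{ij}(t)=\log|d(t)|-\log|d(t+1)|+O(\tau_i^{-2}+N^{-1}).
\]
We sum over $0\le t<t_i-\tau_0$. The number $|d(0)|$ is comparable to $N$. The number
\[
|d(t_i-\tau_0)|=|x_i-x_j+\tau_0w_i-(t_j-t_i+\tau_0)\bar w_j|
\]
is comparable to $1+|i-j|$, as one sees from the imaginary and real parts in turn.
\end{proof}

\begin{remark}\label{RemMean}
Take $I=\{i\}$ and use $\int(F(a-r)-F(b-r))\,dr=a-b$. Then \eqref{sandwich} gives $|\E_0Y_i|\le C$. So for deterministic $\mu$-regular top levels, $\E H$ and $N\hh$ differ by $O(1)$, uniformly on compact subsets of $\LL$.
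\end{remark}

\subsection{Log-correlated Gaussian fields}\label{S43}
Let $d\in\{1,2\}$ and
\[
\mm_d(L)=\sqrt{2d}\,\log L-\frac{3}{2\sqrt{2d}}\log\log L.
\]
Consider a sequence of centered Gaussian fields $X$ on cubes in $\mathbb Z^d$ of side $L=2^n\to\infty$, such that
\begin{equation}\label{logcor2}
\E X_iX_j=\log\frac{L}{1+|i-j|}+O(1)
\end{equation}
uniformly. We use two published results.
\begin{enumerate}
\item[(G1)] Under \eqref{logcor2}, the sequence $\max_iX_i-\mm_d(L)$ is tight \cite[Theorem 1.2]{DRZ}.
\item[(G2)] Let $(\mathsf B_v)$ be the positions in generation $n$ of a binary branching random walk with independent standard Gaussian steps. Put $a=\sqrt{2\log2}$. For $\gamma>a$, the sum $\sum_v\exp\big(\gamma(\mathsf B_v-an+\frac{3}{2a}\log n)\big)$ converges in law to a finite random variable \cite{Webb,Mad}.
\end{enumerate}

\begin{lemma}\label{LemGauss}
Under \eqref{logcor2}, the sequence $S_\gamma(X)-\mm_d(L)$ is tight for every $\gamma>\sqrt{2d}$.
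\end{lemma}

\begin{proof}
Tightness from below follows from (G1), since $S_\gamma(X)\ge\max X$. For the other direction we use the standard comparison with a tree. Halve the cube repeatedly, cycling through the coordinates. This identifies its points with the leaves of a binary tree of depth $dn$. Let $\mathsf B$ be the branching random walk on this tree with step variance $d^{-1}\log2$. By (G2), $S_\gamma(\mathsf B)-\mm_d(L)$ is tight from above.

Two points with $l$ common generations are at distance at most $CL2^{-l/d}$. Hence $\E\mathsf B_i\mathsf B_j\le\E X_iX_j+C_5$ for a constant $C_5>0$. Let $X'$ be obtained by adding to all $X_i$ one independent centered Gaussian variable of variance $C_5$. Let $\mathsf B'$ be obtained by adding to the $\mathsf B_i$ independent centered Gaussian variables, of bounded variance, so that $\mathsf B'_i$ and $X'_i$ have equal variances. Off the diagonal, the covariance of $X'$ is at least that of $\mathsf B'$, and $\partial_i\partial_jF\le0$. Gaussian interpolation therefore gives $\E F(X'-r)\le\E F(\mathsf B'-r)$ for all $r$. Finally, $\E[e^{\gamma S_\gamma(\mathsf B')}\mid\mathsf B]\le Ce^{\gamma S_\gamma(\mathsf B)}$. So tightness from above passes from $\mathsf B$ to $\mathsf B'$, then to $X'$, and then to $X$.
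\end{proof}

\subsection{Proofs of the main results}\label{S44}

\begin{proof}[Proof of Theorems \ref{ThmD} and \ref{ThmC}]
Put $d=2$ for part (a) and $d=1$ for part (b). The centering in the theorems is $\mm_d(N)/(\pi\sqrt\beta)$. Let $\KK'\subset\LL$ be a compact neighborhood of $\KK$, or of $J\times\{s\}$.

First let $I\subset N\KK'$ be a lattice square if $d=2$, or a lattice interval on the line $t=t_N$ if $d=1$, whose side is a power of two comparable to $N$. Let $\gamma>2\sqrt\beta$. By \eqref{logcor} and Lemma \ref{LemGauss}, applied to $\sqrt\beta X$, the sequence $S_\gamma(X)-\mm_d(N)/\sqrt\beta$ is tight. By $\mu$-regularity, the event in Proposition \ref{PropMain} has probability arbitrarily close to one when $A_0$ is large. So \eqref{sandwich} shows that $S_\gamma(\pm Y)-\mm_d(N)/\sqrt\beta$ is tight. The same holds with $2\gamma$ in place of $\gamma$. Since $\sum_ie^{2\gamma y_i}\le e^{\gamma\max y}\sum_ie^{\gamma y_i}$, every vector $y$ satisfies
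\[
2S_{2\gamma}(y)-S_\gamma(y)\le\max_iy_i\le S_\gamma(y).
\]
Hence $\max_{i\in I}(\pm Y_i)-\mm_d(N)/\sqrt\beta$ is tight.

The set of points $(x,t)$ that enter $\mathsf M_N^\pm$ contains one such $I$, which gives tightness from below. The integer points within distance one of this set, on the same levels, are covered by a bounded number of such $I$. The function $H$ is monotone in $x$, and $\hh$ is Lipschitz on $\KK'$. So the supremum over real $x$ exceeds the maximum over these integer points by at most a constant. This gives tightness from above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorG}]
Take $N=2n$, and let $\ell^N/N$ be the Gaussian $\beta$-ensemble of size $N$, normalized as in the statement. The resulting process is the Hermite $\beta$-corners process, each level of which is a Gaussian $\beta$-ensemble with the same one-particle weight \cite{GS}. Thus $\ell^n/\sqrt{nN}$ has the law of the ordered points $y_r$.

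Let $\mu$ be the semicircle law on $[-2,2]$. With probability tending to one, all $\ell^N_r/N$ lie in $[-3,3]$. Conditionally on this event, the variable $\sum_r(\zeta-\ell_r^N/N)^{-1}-N\pp(\zeta)$ has bounded mean and variance, uniformly on compact subsets of $\mathbb C\setminus[-3,3]$ \cite{BoGu}. By Cauchy's formula, \eqref{reg} is at most a constant times the integral of the modulus of this variable over a fixed contour around $[-3,3]$. So the top levels are $\mu$-regular.

Here $w=1/\pp$ and $\zeta=\pp+1/\pp$, so $x=\pp+(1-s)/\pp$. It follows that $\LL=\{(x,s):0<s<1,\ |x|<2\sqrt{1-s}\}$. We apply part (b) of Theorem \ref{ThmC} with $t_N=n$ and the interval $J/\sqrt2$. In particular $H(Nx,n)/N$ converges in probability to $\hh(x,1/2)$ there. The semicircle law for level $n$ then identifies $N\hh(x/\sqrt2,1/2)$ with $\frac n{2\pi}\int_x^2\sqrt{4-y^2}\,dy$, and the corollary follows.
\end{proof}

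\end{document}
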